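\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate,url}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbf{E}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{A Kakeya estimate for sticky sets using entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Besicovitch set in $\R^n$ contains a unit segment in each direction, and it is sticky if these segments can be taken from a family of lines of packing dimension $n-1$. Kulkarni showed that sticky Besicovitch sets have Hausdorff dimension at least $0.60376707287\,n+O(1)$. This paper gives a short proof of the stronger bound $(2n+1)/3$, and of the corresponding volume estimate for sticky families of tubes. No earlier Kakeya estimate or structure theorem is used. The tools are the basic inequalities for Shannon entropy, the pigeonhole principle, and the formula for the determinant of a rank-one perturbation.
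\end{abstract}

\section{Introduction}

\subsection{Background}
A compact set $K\subseteq\R^n$ is a \emph{Besicovitch set} if every direction is the direction of some unit segment in $K$. The Kakeya conjecture predicts that $K$ then has Hausdorff dimension $n$. Wolff~\cite{Wolff} proved the lower bound $(n+2)/2$, and Katz and Tao~\cite{KT} improved it in high dimensions by arithmetic methods. Polynomial methods led to Kakeya maximal estimates at dimension $(2-\sqrt2)n+O(1)$~\cite{HRZ,Zahl}. The properties called stickiness, planiness and graininess were isolated by Katz, {\L}aba and Tao~\cite{KLT}, and studied in higher dimensions by {\L}aba and Tao~\cite{LT}. Wang and Zahl settled the sticky case in $\R^3$~\cite{WZ} on their way to the full three-dimensional conjecture~\cite{WZ3}, and Rai Choudhuri~\cite{RC} obtained the bound $13/4$ for sticky sets in $\R^4$. As reported in~\cite{Kul}, a manuscript of OpenAI~\cite{OpenAI} proves the local smoothing conjecture, and with it the Kakeya conjecture, in all dimensions. Nothing from that manuscript is used here.

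The closest earlier work is Kulkarni's bound $0.60376707287\,n+O(1)$ for sticky sets~\cite{Kul}. Its proof applies the structure theorem of~\cite{WZ} to an extremal family of tubes and then splits into two cases. The broad case rests on Zahl's $k$-linear estimate~\cite{Zahl}. The plany case rests on an extension of the planebrush of Katz and Zahl~\cite{KZ}, together with maximal estimates in lower dimensions. The present paper proves Kulkarni's theorem, with a larger exponent, without any of these inputs and without a case distinction.

Several ideas below are borrowed. In the programme of Katz and Tao recorded in~\cite{TaoBlog}, and carried out in $\R^3$ in~\cite{WZ}, multiplicities multiply across scales, and the horizontal slices of a rescaled thick tube are unions of parallel grains. Lemmas~\ref{lem-range} and~\ref{lem-grainy} are entropy versions of these two principles. Splitting entropy over scales, and looking for directions in which a measure is saturated, follows Hochman and Shmerkin~\cite{HS} and Hochman~\cite{Hoch}. Conditionally independent copies are the entropy form of the Cauchy--Schwarz steps in~\cite{KT}. The determinant pigeonholing in Subsection~\ref{subsec-grains} is known in learning theory as the elliptical potential argument~\cite{APS}. The last step is a form of the bush argument~\cite{Bourgain}, with a grain in place of a point.

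\subsection{Notation}
Let $n\geq2$ and $m:=n-1$. Constants implicit in $\lesssim$, $\sim$ and $O(\cdot)$ depend only on $n$, unless stated otherwise. Logarithms are to base $2$. For a number or vector $y$, let $[y]_a:=2^{-a}\lfloor2^ay\rfloor$, with integer parts taken in each coordinate.

\emph{Tubes and lines.} A \emph{$\delta$-tube} is the set of points within $\delta$ of a unit segment. A \emph{shading} of a family $\T$ of $\delta$-tubes chooses, for each $T\in\T$, a union $Y(T)$ of $\delta$-cubes of the standard grid, each of which meets $T$. Put $E_\T:=\bigcup_{T\in\T}Y(T)$. A pair $\ell=(p,v)\in\R^m\times\R^m$ is identified with the map $\ell(s)=p+sv$, and with its graph, a line in $\R^n$. The variable $s$ is called \emph{time} and $v$ is the \emph{slope}.

\emph{Entropy.} All random variables take finitely many values, and $H$ is Shannon entropy. The chain rule, submodularity, and the fact that conditioning does not increase entropy are used freely; see~\cite[Chapter~2]{CT}. If $\xi$ has at most $A(F)$ possible values once $F$ is known, then $H(\xi\mid F)\leq\E\log A(F)$. When $A=O(1)$, the variable $F$ is said to \emph{essentially determine} $\xi$. In that case $H(\zeta\mid F)\leq H(\zeta\mid\xi)+O(1)$ for every $\zeta$. Finally, Gibbs' inequality with the summable weights $(2+|y|)^{-m-1}$ on $\Z^m$ gives
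\begin{equation}\label{eq-gibbs}
H(\xi)\lesssim\E\log(2+|\xi|)\qquad\text{for every $\Z^m$-valued }\xi.
\end{equation}

\subsection{Main results}

\begin{definition}[Sticky family]
A family $\T$ of $\delta$-tubes with $\delta$-separated directions is \emph{$\varepsilon$-sticky} if $\#\T\geq\delta^{-m+\varepsilon}$ and if, for each $\delta<\theta<1$, there are at most $\delta^{-\varepsilon}\theta^{-m}$ $\theta$-tubes such that every $T\in\T$ lies in one of them.
\end{definition}

A family that is sticky in the sense of~\cite{Kul} has $\gtrsim\delta^{-m+\varepsilon/2}$ tubes, and its $\theta$-parents have $\theta$-separated directions, so there are $O(\theta^{-m})$ of them. It is therefore $\varepsilon$-sticky for any given $\varepsilon>0$ once $\delta$ is small.

\begin{theorem}\label{thm-main}
Let $d=(2n+1)/3$. For each $\kappa>0$ there are $\varepsilon,\delta_0>0$ with the following property. If $\delta\leq\delta_0$, and $\T$ is an $\varepsilon$-sticky family of $\delta$-tubes in $\R^n$ with a shading such that $|Y(T)|\geq\delta^\varepsilon|T|$ for all $T\in\T$, then
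\[|E_\T|\geq\delta^{n-d+\kappa}.\]
\end{theorem}

It follows that sticky Besicovitch sets have Hausdorff dimension at least $(2n+1)/3$ (Corollary~\ref{cor-dim}). Theorem~\ref{thm-main} contains the main theorem of~\cite{Kul}, including the explicit exponent obtained there for each $n\geq5$. That exponent is
\[\max_{3\leq k\leq n-1}\min\Big\{n-\frac{(n-k)(n-2+k-d_k)+n-2}{3(n-k)+2},\ \frac{n^2+n+k^2-k}{2n}\Big\},\]
where $d_k=\max\{(2-\sqrt2)k,(k+2)/2\}$. For $k\geq4$ the first entry is less than $(2n+1)/3$, because $k-d_k\geq1$. For $k=3$ the second entry is less than $(2n+1)/3$, because $n^2-n>18$.

The theorem is deduced from the following bound on the entropy of the lines through a typical point.

\begin{proposition}\label{prop-entropy}
For each $\kappa>0$ there is $\varepsilon>0$ such that the following holds for all large integers $M$. Let $\ell=(p,v)\in[-2,2]^{2m}$ be a random line and let $t,u\in2^{-M}\Z\cap[0,1)$ be random times. Suppose that
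\begin{enumerate}[(i)]
\item $H([\ell]_a\mid[v]_a)\leq\varepsilon M$ for every integer $0\leq a\leq M$;
\item $H(t,u\mid\ell)\geq(2-\varepsilon)M$;
\item $(\ell,u)$ has the same law as $(\ell,t)$, and $|t-u|\geq2^{-\varepsilon M}$ always.
\end{enumerate}
Then
\[H\big([\ell]_M\bigm|t,[\ell(t)]_M\big)\leq(m/3+\kappa)M.\]
\end{proposition}

\subsection{Outline}
The following model explains the exponent. Let $x$ and $x'$ be the positions of a random line at two times, and let $z$ be its slope. Suppose that $z$ has entropy $h$ and determines the line, and that $H(x)=H(x')=h-\sigma$. Suppose also that there is a subspace, carrying entropy $r$ and with quotient map $\Gamma$, such that $x$ is uniform on its cosets (\emph{graininess}) and $x$ determines $\Gamma z$ (\emph{planiness}). Since $x'$ and $\Gamma x$ determine $\Gamma z$, the submodularity inequality
\[H(x,x',\Gamma z)+H(\Gamma z)\leq H(x,\Gamma z)+H(x',\Gamma z)\]
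gives $h+(h-r)\leq(h-\sigma)+\big(2(h-\sigma)-r\big)$. The unknown $r$ cancels, and $\sigma\leq h/3$.

Section~\ref{sec-entropy} proves Proposition~\ref{prop-entropy} by finding a block of scales on which this model holds up to small errors. Section~\ref{sec-sticky} translates the result into statements about tubes and about Besicovitch sets.

\section{An entropy estimate for sticky families of lines}\label{sec-entropy}

Throughout this section $\ell,t,u$ are as in Proposition~\ref{prop-entropy}. Let $J\geq2$ be an integer, to be chosen at the end in terms of $n$ and $\kappa$. Put $D:=J^4$ and $\varepsilon:=\frac12J^{-D-3}$, and let $M$ be large in terms of $J$. Implicit constants do not depend on $J$.

\subsection{Reduction to an additive range of scales}
For integers $0\leq a\leq b\leq M$, define
\[Q(a,b):=\Big([\ell]_a,\ [t]_{b-a},\ \big[(\ell-[\ell]_a)(t)\big]_b\Big),\qquad f(a,b):=H\big([\ell]_b\bigm|Q(a,b)\big).\]
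Thus $Q(a,b)$ records the $2^{-a}$-tube containing $\ell$ and, after that tube is rescaled to unit size, the $2^{a-b}$-cube containing the point $(t,\ell(t))$. The number $f(a,b)$ is the logarithmic multiplicity of the rescaled family, and $0\leq f(a,b)\leq2m(b-a)$. Since $\ell-[\ell]_a$ has slope $O(2^{-a})$,
\begin{equation}\label{eq-box}
(\ell-[\ell]_a)(t)=([\ell]_b-[\ell]_a)([t]_{b-a})+O(2^{-b}).
\end{equation}
In particular, $([\ell]_b,[t]_{b-a})$ essentially determines $Q(a,b)$.

Let $a\leq b\leq c\leq M$. Then $Q(a,c)$ determines $Q(a,b)$. Also $([\ell]_b,Q(a,c))$ essentially determines $Q(b,c)$, because
\[(\ell-[\ell]_b)(t)=(\ell-[\ell]_a)(t)-([\ell]_b-[\ell]_a)([t]_{c-a})+O(2^{-c}).\]
By the chain rule, $f$ is therefore subadditive:
\begin{equation}\label{eq-subadd}
f(a,c)\leq H\big([\ell]_b\bigm|Q(a,c)\big)+f(b,c)+O(1)\leq f(a,b)+f(b,c)+O(1).
\end{equation}

\begin{lemma}[An additive range]\label{lem-range}
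There are $\sigma\geq0$ and integers $a_i=a_0+iN\in[0,M]$, $0\leq i\leq J$, with $N\geq M/(2J^D)$, such that $f(0,M)\leq\sigma M+O(J^D)$ and the following holds with $\eta:=N/J^3$. For $0\leq i<j\leq J$,
\begin{align}
f(a_i,a_j)&=(j-i)\sigma N+O(\eta),\label{eq-linear}\\
H\big([\ell]_{a_j}\bigm|Q(a_i,a_J)\big)&\geq f(a_i,a_j)-O(\eta).\label{eq-noloss}
\end{align}
\end{lemma}

\begin{proof}
Let $M'$ be the largest multiple of $J^D$ not exceeding $M$. For $0\leq k\leq D$, cut $[0,M']$ into $J^k$ equal intervals $[a,b]$, and let $\sigma_k$ be the largest value of $f(a,b)/(b-a)$ among them. Since $0\leq\sigma_k\leq2m$, there is a least $k<D$ with $\sigma_{k+1}\leq\sigma_k+2m/D$. Put $\sigma:=\sigma_k$. By minimality $\sigma\geq\sigma_0$, so \eqref{eq-subadd} gives $f(0,M)\leq\sigma M+O(J^D)$.

Let $[a_0,a_J]$ be an interval attaining $\sigma_k$, and cut it into $J$ intervals $[a_i,a_{i+1}]$ of equal length $N$. Each has $f(a_i,a_{i+1})\leq\sigma N+2mN/D$. Since $JN/D=\eta$, subadditivity gives the upper bound in \eqref{eq-linear}. The lower bound follows from the upper bound and
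\[J\sigma N=f(a_0,a_J)\leq f(a_0,a_i)+f(a_i,a_j)+f(a_j,a_J)+O(1).\]
By the first inequality in \eqref{eq-subadd}, the left side of \eqref{eq-noloss} is at least $f(a_i,a_J)-f(a_j,a_J)-O(1)$. Now apply \eqref{eq-linear}.
\end{proof}

Fix this range of scales. Note that $\varepsilon M\leq\eta$, and that $\eta\geq1$ for large $M$. For a line or a slope, a subscript $i$ will mean rounding at scale $2^{-a_i}$; thus $\ell_i=[\ell]_{a_i}$ and $v_i=[v]_{a_i}$. Also write $t_i:=[t]_{iN}$ and $Q_{ij}:=Q(a_i,a_j)$.

\subsection{Companion lines}
Given $(\ell,t,u)$, draw lines $\ell^i=(p^i,v^i)$, $0\leq i<J$, independently, with $\ell^i$ taken from the conditional law of $\ell$ given $Q_{iJ}$. Then $(\ell^i,Q_{iJ})$ has the same law as $(\ell,Q_{iJ})$. Moreover, conditionally on $Q_{iJ}$, the \emph{companion} $\ell^i$ is independent of $\ell$, $t$, $u$ and the other companions.

The lines $\ell^i$ and $\ell$ lie in the same thick tube and nearly meet at time $t$:
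\begin{equation}\label{eq-meet}
\ell^i_i=\ell_i,\qquad\ell^i(t)=\ell(t)+O(2^{-a_J}).
\end{equation}
Indeed, by \eqref{eq-box} and the equality of laws, both $(\ell-\ell_i)(t_{J-i})$ and $(\ell^i-\ell_i)(t_{J-i})$ are within $O(2^{-a_J})$ of the last entry of $Q_{iJ}$. The slope of $\ell^i-\ell$ is $O(2^{-a_i})$, so replacing $t_{J-i}$ by $t$ costs another $O(2^{-a_J})$. The rescaled difference of the slopes is
\[w_i:=2^{a_{i+1}}(v^i_{i+1}-v_{i+1})\in\Z^m,\qquad|w_i|\lesssim2^N.\]

The next lemma says that a coarse line through a point carries almost no information about the fine position of that point.

\begin{lemma}[Near independence]\label{lem-indep}
Let $0\leq i<j\leq J$, and let $\lambda$ be either $\ell$ or $\ell^i$. Suppose that $F$ essentially determines $Q_{ij}$, and that $(\xi,F)$ is independent of $\lambda$ conditionally on $Q_{iJ}$. Then
\[H(\xi\mid F,\lambda_j)\geq H(\xi\mid F)-O(\eta).\]
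\end{lemma}

\begin{proof}
By the chain rule, the two hypotheses, and \eqref{eq-noloss},
\begin{align*}
H(\xi\mid F)-H(\xi\mid F,\lambda_j)&=H(\lambda_j\mid F)-H(\lambda_j\mid F,\xi)\\
&\leq H(\lambda_j\mid Q_{ij})+O(1)-H(\lambda_j\mid Q_{iJ})\lesssim\eta.\qedhere
\end{align*}
\end{proof}

In particular, suppose that $F$ determines $(\ell_{i+1},t_1)$, and that $\xi$ and $F$ are functions of $\ell$, $t$, $u$ and the companions other than $\ell^i$. Then the case $\lambda=\ell^i$, $j=i+1$ gives
\begin{equation}\label{eq-reveal}
H(\xi\mid F,w_i)\geq H(\xi\mid F)-O(\eta).
\end{equation}

\subsection{Graininess and planiness}\label{subsec-grains}
The grains are built from the vectors $w_i$. Define
\[\Sigma_i:=\mathrm{Id}+\sum_{k<i}w_kw_k^{\mathsf T},\qquad S_i:=\Sigma_i^{-1/2},\qquad g_i:=\big(1+|S_iw_i|^2\big)^{1/2}.\]
Since $\mathrm{Id}\leq\Sigma_i\leq\Sigma_{i+1}$ and $w_iw_i^{\mathsf T}\leq\Sigma_{i+1}$ as quadratic forms,
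\begin{equation}\label{eq-norms}
|S_{i+1}y|\leq|S_iy|\leq|y|\quad\text{for all }y\in\R^m,\qquad|S_{i+1}w_i|\leq1.
\end{equation}
The identity $\det(\mathrm{Id}+yy^{\mathsf T})=1+|y|^2$, with $y=S_iw_i$, gives $\det\Sigma_{i+1}=g_i^2\det\Sigma_i$. Hence $\sum_{i<J}\log g_i=\frac12\log\det\Sigma_J\lesssim N$, and there is an index $0\leq j<J$ with
\begin{equation}\label{eq-stable}
\E\log g_j\lesssim N/J.
\end{equation}
Fix this $j$, and put
\[Z:=(\ell_j,t_1,w_0,\ldots,w_{j-1}),\qquad r:=\sum_{i<j}\E\log g_i=\E\log\sqrt{\det\Sigma_j}.\]
For $i\leq j$, the map $\Gamma_iy:=\lfloor S_iy\rfloor$ is determined by $Z$. Write $\Gamma:=\Gamma_j$, and call its level sets \emph{grains}. A grain is a parallelepiped of volume $\sqrt{\det\Sigma_j}$. By \eqref{eq-norms}, the unit cubes centered at its integer points lie in a bounded dilate of it, so it contains $O(\sqrt{\det\Sigma_j})$ integer points.

Inside the thick tube $\ell_j$, the rescaled positions and slope of $\ell$ are the integer vectors
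\[x:=\big\lfloor2^{a_{j+1}}(\ell-\ell_j)(t)\big\rfloor,\qquad x':=\big\lfloor2^{a_{j+1}}(\ell-\ell_j)(u)\big\rfloor,\qquad z:=2^{a_{j+1}}(v_{j+1}-v_j).\]
Note that $Q_{j,j+1}=(\ell_j,t_1,2^{-a_{j+1}}x)$.

\begin{lemma}[Graininess]\label{lem-grainy}
$H(\Gamma x\mid Z)\leq H(x\mid Z)-r+O(N/J)$.
\end{lemma}

\begin{proof}
Fix $i<j$, and let $F:=(Z,\ell^i,t_{j-i})$. The idea is that, given $F$, the point $x$ still slides freely along a translate of the segment $[0,1]w_i$. Write $t=t_{j-i}+2^{-(j-i)N}\tau$, with $0\leq\tau<1$. By \eqref{eq-meet}, and since $2^{a_{i+1}}(v^i-v_j)=w_i+O(1)$,
\begin{equation}\label{eq-slide}
x=y+\tau w_i+O(1),\qquad\text{where }y:=2^{a_{j+1}}(\ell^i-\ell_j)(t_{j-i})\text{ is determined by }F.
\end{equation}

The first step is to show that $\xi:=\lfloor2^N\tau\rfloor$, a block of $N$ binary digits of $t$, has almost full entropy given $F$. Hypothesis (ii) gives $H(t\mid\ell)\geq M-\eta$. The other digits of $t$ carry at most $M-N$ bits, so $H(\xi\mid\ell,t_{j-i})\geq N-\eta$. Both $\xi$ and $t_{j-i}$ are functions of $Q_{iJ}$, because $j<J$. The equality of laws therefore shows that $H(\xi\mid\ell^i,t_{j-i})\geq N-\eta$, and that $(\ell^i,t_{j-i})$ essentially determines $Q_{ij}$. Lemma~\ref{lem-indep} with $\lambda=\ell$ now gives
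\[H(\xi\mid\ell^i,t_{j-i},\ell_j)\geq N-O(\eta).\]
These conditioning variables determine $t_1$ and $w_i$. Adding the remaining $w_k$, $k<j$, one at a time by \eqref{eq-reveal} yields $H(\xi\mid F)\geq N-O(J\eta)$.

By \eqref{eq-slide} and \eqref{eq-norms}, the pair $(F,\Gamma_ix)$ locates $\tau S_iw_i$ to within $O(1)$. It thus confines $\tau\in[0,1)$ to an interval of length $O(1/g_i)$. Since $g_i\lesssim2^N$, this leaves $O(2^N/g_i)$ values of $\xi$. Hence
\[H(\Gamma_ix\mid F)\geq H(\xi\mid F)-H(\xi\mid F,\Gamma_ix)\geq\E\log g_i-O(J\eta).\]

By \eqref{eq-norms}, the pair $(Z,\Gamma_ix)$ essentially determines $\Gamma_{i+1}x$. So does $F$, by \eqref{eq-slide} and the bound $|S_{i+1}w_i|\leq1$. Therefore
\begin{align*}
H(\Gamma_ix\mid Z)-H(\Gamma_{i+1}x\mid Z)&\geq H(\Gamma_ix\mid\Gamma_{i+1}x,Z)-O(1)\\
&\geq H(\Gamma_ix\mid F)-O(1)\geq\E\log g_i-O(J\eta).
\end{align*}
Sum over $i<j$, and use $\Gamma_0x=x$ and $J^2\eta=N/J$.
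\end{proof}

\begin{lemma}[Planiness]\label{lem-plany}
$H(\Gamma z\mid x,Z)\lesssim N/J$.
\end{lemma}

\begin{proof}
The pair $(x,Z)$ determines $Q_{j,j+1}$, and none of $x$, $Z$, $\Gamma z$ involves $\ell^j$. By Lemma~\ref{lem-indep} with $\lambda=\ell^j$,
\[H(\Gamma z\mid x,Z)\leq H(\Gamma z\mid x,Z,\ell^j_{j+1})+O(\eta).\]
The conditioning on the right determines $z+w_j=2^{a_{j+1}}(v^j_{j+1}-v_j)$, and hence $\Gamma(z+w_j)$. So the entropy on the right is at most that of $\Gamma z-\Gamma(z+w_j)$. This is an integer vector of length $O(g_j)$, and the lemma follows from \eqref{eq-gibbs} and \eqref{eq-stable}.
\end{proof}

\subsection{Proof of the entropy estimate}

\begin{proof}[Proof of Proposition~\ref{prop-entropy}]
Let $h:=H(z\mid\ell_j)$, so that $h\leq mN$, and let $H^*$ denote entropy conditional on $(Z,t,u)$. Hypothesis (ii) gives $H(t,u)-H(t,u\mid\ell)\leq\eta$, and hence $H(z\mid\ell_j,t,u)\geq h-\eta$. Adding $w_0,\ldots,w_{j-1}$ by \eqref{eq-reveal} gives
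\begin{equation}\label{eq-slope}
H^*(z)\geq h-O(N/J).
\end{equation}
Hypothesis (i) gives $H(\ell_{j+1}\mid\ell_j)\leq h+\eta$. Since $(\ell_{j+1},t_1)$ essentially determines $x$,
\[H(x\mid\ell_j,t_1)+f(a_j,a_{j+1})=H(x,\ell_{j+1}\mid\ell_j,t_1)\leq h+O(\eta).\]
By hypothesis (iii), the same holds with $x'$ and $[u]_N$ in place of $x$ and $t_1$. So \eqref{eq-linear} shows that
\begin{equation}\label{eq-slice}
H^*(x),\quad H^*(x'),\quad H(x\mid Z)\ \leq\ h-\sigma N+O(\eta).
\end{equation}

Next, $x'-x=(u-t)z+O(1)$ and $|u-t|\geq2^{-\eta}$. Given $(Z,t,u)$, the pair $(x,x')$ therefore leaves $O(2^{m\eta})$ values of $z$. Applying $S_j$ to the same identity shows that $(\Gamma x,x')$ leaves $O(2^{m\eta})$ values of $\Gamma z$. Thus, up to errors $O(N/J)$,
\begin{alignat*}{2}
H^*(x,x',\Gamma z)&\geq h&&\text{by \eqref{eq-slope},}\\
H^*(\Gamma z)&\geq h-r&&\text{by \eqref{eq-slope} and the size of a grain,}\\
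H^*(x,\Gamma z)&\leq h-\sigma N&&\text{by Lemma~\ref{lem-plany} and \eqref{eq-slice},}\\
H^*(x',\Gamma z)&\leq H^*(x')+H^*(\Gamma x)\leq2(h-\sigma N)-r\qquad&&\text{by Lemma~\ref{lem-grainy} and \eqref{eq-slice}.}
\end{alignat*}
By submodularity, the sum of the first two left sides is at most the sum of the last two. Hence
\[2h-r\leq3(h-\sigma N)-r+O(N/J),\]
and $\sigma\leq m/3+O(1/J)$. Since $[\ell]_0$ takes $O(1)$ values, Lemma~\ref{lem-range} gives
\[H\big([\ell]_M\bigm|t,[\ell(t)]_M\big)\leq f(0,M)+O(1)\leq\big(m/3+O(1/J)\big)M+O(J^D).\]
Choose $J$ large in terms of $n$ and $\kappa$, and then take $M$ large.
\end{proof}

\section{The volume and dimension of sticky sets}\label{sec-sticky}

\subsection{Proof of the volume estimate}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Take $\varepsilon<\kappa/8$ so small that Proposition~\ref{prop-entropy} holds with $\kappa/2$ and $4\varepsilon$ in place of $\kappa$ and $\varepsilon$. Choose $M$ with $2^{-M}\sim\delta$. By stickiness at $\theta=1/2$, there are $\gtrsim\delta^{-m+2\varepsilon}$ tubes of $\T$ that lie in a single $\frac12$-tube and whose directions have their largest coordinate, in absolute value, in the same position. Keep only these tubes, and use that coordinate as time. After a translation and a dilation by $1/4$, which affect only constants, they lie in $[\frac14,\frac34]\times[-1,1]^m$, and their axes are lines in $[-2,2]^{2m}$. Let $\ell=(p,v)$ be the axis of a uniformly random one.

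The axes of two tubes in a common $\theta$-tube differ by $O(\theta)$. So for $0\leq a\leq M$, stickiness gives $H([\ell]_a)\leq ma+\varepsilon M+O(1)$. Since the directions are separated, each value of $[v]_a$ arises from $O(2^{m(M-a)})$ tubes, and
\begin{equation}\label{eq-directions}
H([v]_a)\geq ma-2\varepsilon M-O(1).
\end{equation}
Subtracting gives hypothesis (i).

Each shading consists of $\gtrsim\delta^{\varepsilon-1}$ cubes, and $O(1)$ of these meet any time interval of length $2^{-M}$. Hence there is an integer $q\sim2^{(1-\varepsilon)M}$ such that each tube has $3q$ times $s\in2^{-M}\Z\cap[0,1)$ at which its axis is within $O(\delta)$ of $E_\T$. Given the tube, pick one of the first $q$ of these times and one of the last $q$, uniformly and independently, and name them $t,u$ in random order. Then $(\ell,t)$ and $(\ell,u)$ have the same law, $|t-u|\geq q2^{-M}$, and $H(t,u\mid\ell)\geq2\log q$. So hypotheses (ii) and (iii) hold for small $\delta$.

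The point $P:=(t,[\ell(t)]_M)$ takes $O(\delta^{-n}|E_\T|)$ values, because $E_\T$ is a union of cubes of side $\sim\delta$. On the other hand, \eqref{eq-directions} and Proposition~\ref{prop-entropy} give
\[H(P)\geq H([v]_M)+H(t\mid\ell)-H([\ell]_M\mid P)\geq\Big(n-\frac m3-\frac\kappa2-3\varepsilon\Big)M-O(1).\]
Thus $|E_\T|\gtrsim\delta^{m/3+\kappa/2+3\varepsilon}$. Since $m/3=n-d$, the theorem follows for small $\delta$.
\end{proof}

\subsection{Application to sticky Besicovitch sets}
Following Wang and Zahl~\cite{WZ}, a compact set $K\subseteq\R^n$ is a \emph{sticky Besicovitch set} if some set $L$ of lines, of packing dimension $n-1$, includes every direction and consists of lines that meet $K$ in at least a unit segment. Here the distance between two lines is the angle between them plus the distance between their points nearest the origin. The discretization below is standard; compare~\cite[Section~2]{WZ}.

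\begin{corollary}\label{cor-dim}
Every sticky Besicovitch set in $\R^n$ has Hausdorff dimension at least $(2n+1)/3$.
\end{corollary}

\begin{proof}
Let $\kappa>0$ and $\alpha>\dim_HK$, and take $\varepsilon$ from Theorem~\ref{thm-main}. Consider the lines of $L$ with directions in a fixed small cap, oriented accordingly, and parametrize each by arclength from its point nearest the origin. For each such line $l$ there is an integer $b$ such that the segment $I_l$ with parameters in $[b,b+1]$ meets $K$ in length at least $1/2$. Packing dimension equals modified upper box dimension~\cite[Chapter~3]{Falconer}, so $L$ is a countable union of sets of upper box dimension less than $m+\varepsilon/2$. Hence one of these sets has a subset $L'$ on which $b$ is constant and whose directions have positive outer measure. On $L'$ the endpoints of $I_l$ are Lipschitz functions of $l$. From now on, implicit constants may depend on $L'$.

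For any large $k_0$, the set $K$ is covered by sets $K_k$, $k\geq k_0$, where $K_k$ is a union of at most $2^{k\alpha}$ dyadic cubes of side $2^{-k}$. Since $\sum_{k\geq k_0}k^{-2}$ is small, each $I_l$ with $l\in L'$ meets some $K_k$ in length at least $k^{-2}$. For the same reason, there is one $k\geq k_0$ for which this happens in a set of directions of outer measure at least $k^{-2}$. Put $\delta:=2^{-k}$, and select $\gtrsim k^{-2}\delta^{-m}$ of these lines with $\delta$-separated directions. Let $\T$ consist of the $\delta$-tubes around their segments $I_l$, each shaded by the cubes of $K_k$ that meet the segment. Then $|Y(T)|\gtrsim k^{-2}|T|$.

For $\theta\geq2\delta$, the bound on the box dimension of $L'$ places the tubes in $O(\theta^{-m-\varepsilon/2})$ $\theta$-tubes. For $\delta<\theta<2\delta$, the same bound holds because $\#\T\lesssim\delta^{-m}$. So if $k_0$ is large, $\T$ is $\varepsilon$-sticky and Theorem~\ref{thm-main} applies. It gives
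\[\delta^{n-\alpha}\geq|E_\T|\geq\delta^{n-(2n+1)/3+\kappa},\]
that is, $\alpha\geq(2n+1)/3-\kappa$. Let $\kappa\to0$ and $\alpha\to\dim_HK$.
\end{proof}

\end{document}
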